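\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\adv}{\mathsf{adv}}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\score}{\mathsf{score}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hset}{\mathcal{H}}
\newcommand{\cset}{\mathcal{C}}
\newcommand{\bset}{\mathcal{B}}
\newcommand{\fset}{\mathcal{F}}

\begin{document}
\title{Beating Factor 2 for $k$-TSP in General Metrics\\ via Cover Advantage}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the $k$-TSP problem we are given a metric, a root and an integer $k$, and we seek a shortest tour through the root that visits at least $k$ points. The best approximation ratio known for it is $2$, due to Garg (2005). For its path version, the $k$-stroll problem, the best ratio known is $2+\eps$. Both bounds come from doubling a tree. We give randomized polynomial-time algorithms that achieve ratio $2-\eps_0$ for both problems in arbitrary metrics, where $\eps_0>0$ is a universal constant.

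Our starting point is the \emph{cover advantage}, which Chen, Khanna and Tan introduced to estimate TSP cost with sublinear resources. We extend it from edges to cycles, and we collect it greedily inside the primal-dual algorithm that builds the tree. The main technical step shows that whenever some closed walk has a substantial advantage, so does a \emph{sparse} cycle, and that sparse cycles can be optimized in polynomial time in any metric.
\end{abstract}

\section{Introduction}

The $k$-TSP problem is a basic partial version of the metric traveling salesman problem (TSP). The input is a metric $w$ on a set $V$ of $n$ vertices, a root $r\in V$ and an integer $k$. The goal is to find a shortest closed walk through $r$ that visits at least $k$ distinct vertices. In the $k$-stroll problem, the walk must instead go from a given vertex $s$ to a given vertex $t$. These problems are standard subroutines for minimum latency and orienteering \cite{CGRT03,CKP12}.

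When $k=n$, one beats the doubled spanning tree by correcting its parities with a matching \cite{Chr76}. The matching is cheap because the optimal tour passes through every vertex of the tree. For general $k$, the tree and the optimal tour may have almost nothing in common, and this argument is lost. In this work we show that factor $2$ can be beaten nevertheless.

\subsection{Our Results}

After the first constant-factor algorithm \cite{BRV99}, the ratio for $k$-TSP was lowered to $3$ by Garg \cite{Gar96}, to $2+\eps$ by Arora and Karakostas \cite{AK06}, and to $2$ by Garg \cite{Gar05}. To our knowledge, no smaller ratio has been obtained for general metrics since then.

\begin{theorem}\label{thm:tsp}
There is a universal constant $\eps_0>0$ and a randomized polynomial-time algorithm that, with high probability, computes a $(2-\eps_0)$-approximate solution of metric $k$-TSP.
\end{theorem}

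For $k$-stroll, the best previous ratio is $2+\eps$, due to Chaudhuri, Godfrey, Rao and Talwar \cite{CGRT03}.

\begin{theorem}\label{thm:stroll}
There is a universal constant $\eps_1>0$ and a randomized polynomial-time algorithm that, with high probability, computes a $(2-\eps_1)$-approximate solution of metric $k$-stroll.
\end{theorem}

The constants $\eps_0$ and $\eps_1$ are tiny, and the degree of the polynomial is enormous. We have not tried to optimize them.

Factor $2$ has been beaten for several neighboring problems. For prize-collecting TSP this was first done in \cite{ABHK11}, and the ratio has since dropped to $1.599$ \cite{BKN24} and to $1.556$ \cite{Li26}. Those guarantees also multiply the total penalty of the unvisited vertices. That total can be far larger than the length of the tour, so they do not carry over to $k$-TSP. Recent algorithms for multiple-depot TSP \cite{ZLX26} and multi-path TSP \cite{AR26} also go below $2$, but there every vertex has to be visited. Finally, Azarmehr and Behnezhad \cite{AB26} beat factor $2$ for estimating TSP cost in sublinear time, the setting in which cover advantage was introduced \cite{CKT22}.

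\subsection{Technical Overview}

\paragraph{Cover advantage.}
Chen, Khanna and Tan \cite{CKT22} compare the length of an edge with the length of the tree path that it covers. Their two-pass streaming algorithm accepts an edge whenever it is short compared with the tree weight that it newly covers. At the end, either the accepted edges save a constant fraction of the doubled tree, or the optimal tour is much longer than the tree. This rule needs no knowledge of the optimal tour, and it certifies something about all tours at once. That is what $k$-TSP requires.

We cannot fix a tree in advance, since it may avoid every place where savings are available. We therefore apply the rule while the primal-dual algorithm of Goemans and Williamson \cite{GW95} grows the tree. Each growing cluster has a randomly elected leader, and we record the cluster's share of the tree cost as a weight on that leader. A cycle through many leaders makes their shares unnecessary. We accept a cycle if it is short compared with the weight that it newly covers, and we return the savings to the clusters. Greedily buying structures that make part of a reference solution redundant is also the idea behind relative greedy algorithms \cite{Zel96,TZ21}. Modified cluster growth was used to beat factor $2$ for Steiner forest \cite{AGHJM25}.

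\paragraph{Finding the cycles.}
The greedy rule now needs a cycle with a good ratio of weight to length, in which no single vertex dominates. Such a cycle may need polynomially many vertices at many different scales. We show that any closed walk can be cut, with small loss, into cycles that have only $O(\rho)$ length inside each ball of radius $\rho$. The metric near such a cycle is essentially one-dimensional, and we optimize over these cycles by dynamic programming. The program follows the ball-carving schemes for doubling metrics \cite{Tal04,BGK16}. The difference is that the input metric is arbitrary, so the decomposition is not known and has to be found by the program as well.

\paragraph{Meeting the quota.}
Putting a price on each vertex gives two tours, one with too few vertices and one with too many, whose suitable average has length below $1.85\cdot\opt$. The usual way of combining two such solutions loses too much. Instead we move from one to the other in small steps, keeping a part of the advantage of at least one of them throughout. We stop when the number of vertices crosses $k$. This requires all accepted cycles to have small diameter. As in \cite{AK06}, we guess a constant number of vertices of the optimal tour. We then show that either a single edge has enough cover advantage, or cycles of small diameter suffice.

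\subsection{Organization}

Section~\ref{sec:adv} defines the cover advantage of a cycle, and Section~\ref{sec:prelim} contains preliminaries. Sections~\ref{sec:cycles}, \ref{sec:grow} and~\ref{sec:quota} present the three subroutines outlined above. Section~\ref{sec:main} proves Theorems~\ref{thm:tsp} and~\ref{thm:stroll}.

\section{Cover Advantage}\label{sec:adv}

For vertices $u,v$ of a tree $T$, let $P^T_{u,v}$ be the tree path between them. Following \cite{CKT22}, the \emph{cover advantage} of the edge $(u,v)$ is $w(P^T_{u,v})-w(u,v)$. If we double $T$, remove one copy of $P^T_{u,v}$ and add $(u,v)$, we get a connected Eulerian multigraph. This proves the following observation.

\begin{observation}\label{obs:link}
If some edge has cover advantage $c$ on $T$, then we can find a closed walk through all vertices of $T$ of length at most $2w(T)-c$.
\end{observation}

We now define the analogous notion for cycles. A \emph{cycle} is a cyclic sequence of distinct vertices. A cycle on two vertices uses its edge twice, and a cycle on one vertex has no edges. Given vertex weights $\beta\ge0$, we write $\beta(X)$ and $\hat\beta(X)$ for the total and the maximum weight of the vertices of $X$.

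\begin{definition}
The \emph{cover advantage} of a cycle $Q$ is $\adv(Q)=\frac32\beta(Q)-w(Q)-4\hat\beta(Q)$.
\end{definition}

In Section~\ref{sec:grow}, buying $Q$ will shorten a doubled tree by $2\beta(Q)$, up to an overhead of $4\hat\beta(Q)$. So a cycle with $\adv(Q)\ge0$ yields a net saving of at least $\beta(Q)/2$.

Let $B(x,\rho)=\{v\in V: w(x,v)\le\rho\}$.

\begin{definition}
A cycle $Q$ is \emph{$\Lambda$-sparse} if, for every vertex $x$ of $Q$ and every $\rho>0$, the sum of $\min\{w(e),\rho\}$ over the edges $e$ of $Q$ with an endpoint in $B(x,\rho)$ is at most $\Lambda\rho$.
\end{definition}

The next two lemmas are proved in Section~\ref{sec:cycles}. The first says that it suffices to look at sparse cycles, and the second says that we can search them.

\begin{lemma}\label{lem:cert}
There is a universal constant $\Lambda\ge 1$ with the following property. Let $Z$ be a closed walk. Suppose that every $\Lambda$-sparse cycle on positive-weight vertices of $Z$ has negative cover advantage. Then $\beta(Z)\le 0.675\,w(Z)+2010\,\hat\beta(Z)$.
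\end{lemma}

\begin{lemma}\label{lem:search}
For every fixed $\Lambda\ge1$, there is a polynomial-time algorithm that, given a metric with positive distances, weights $\beta$ and a vertex $v$, returns a cycle $Q$ through $v$ whose value $\frac32\beta(Q)-w(Q)$ is at least that of every $\Lambda$-sparse cycle through $v$.
\end{lemma}

\section{Preliminaries}\label{sec:prelim}

A \emph{tour} is a connected Eulerian multigraph that contains $r$. We write $|C|$ for the number of vertices of a tour $C$. Shortcutting turns a tour into a cycle on the same vertices that is no longer. The input may have distinct vertices at distance $0$. We remove this possibility in Section~\ref{sec:main}, and Sections~\ref{sec:cycles} to~\ref{sec:quota} assume positive distances.

\begin{lemma}[\cite{CGRT03}; see also \cite{CKP12}]\label{lem:cgrt}
For every fixed $\xi>0$, there is a polynomial-time algorithm that, given $s$, $t$ and $k$, returns a tree with at least $k$ vertices that contains $s$ and $t$. Its weight is at most $1+\xi$ times the length of a shortest $s$-$t$ walk that visits $k$ vertices.
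\end{lemma}

In this lemma, and in $k$-TSP itself, we may also declare a set $W$ of vertices \emph{mandatory}. To do so, we add $n$ co-located copies of each vertex of $W$ and raise $k$ by $n|W|$.

\paragraph{Scales.}
Let $\gamma>0$ be a sufficiently small universal constant. The constants hidden in $O(\cdot)$ do not depend on $\gamma$. Given an estimate $L$ of the optimum, we set
\[\Gamma=\gamma L,\qquad \Delta=\gamma^2L,\qquad h=\gamma^4L.\]

\paragraph{Skeletons and local tours.}
A \emph{skeleton} is a sequence $x_0=r,x_1,\dots,x_m=r$ of \emph{waypoints} such that $w(x_{i-1},x_i)\le2h$ for all $i$, and every vertex of $V$ is within distance $h$ of a waypoint. We denote the set of waypoints by $W$. A tour $P$ is \emph{local} if it contains $W$, satisfies $|P|\ge k$ and $w(P)\le L$, and its vertices are covered by at most $13/\gamma^2$ closed walks of diameter at most $4\Delta$ each and of total length at most $(1+42\gamma^2)L$.

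\begin{lemma}\label{lem:local}
Let $P$ be a cycle with $|P|\ge k$ and $w(P)\le L$. Suppose that the waypoints cut $P$ into $m\le 2L/h$ segments of length at most $2h$. If some tree $T$ that contains $W$ satisfies $w(P^T_{x_{i-1},x_i})\le3h$ for all $i$, then $P$ is local.
\end{lemma}

\begin{proof}
Let $d(v)$ be the distance from $r$ to $v$ in $T$, and pick $\xi\in[0,\Delta)$ uniformly at random. \emph{Cut} each edge of $T$ whose endpoints have different values of $\lfloor(d(v)+\xi)/\Delta\rfloor$. An edge $e$ is cut with probability at most $w(e)/\Delta$, and each remaining component has diameter at most $2\Delta$. Let $N$ be the number of pairs $(i,e)$ such that $e$ is a cut edge on $P^T_{x_{i-1},x_i}$. Then $\E[N]\le 3hm/\Delta\le6/\gamma^2$, and we fix $\xi$ so that $N\le6/\gamma^2$. Call segment $i$ \emph{crossing} if its tree path has a cut edge.

Replace each crossing segment of $P$ by its tree path, and then delete the $N$ cut-edge steps on these paths. This leaves at most $\max\{N,1\}$ walks, each within distance $h$ of a single component and with both ends in that component. The $m$ tree paths together form a closed walk in $T$, so they use every cut edge an even number of times. Hence each vertex is an end of our walks an even number of times. We can therefore concatenate them into closed walks, each within distance $h$ of a single component. These have diameter at most $2\Delta+2h\le4\Delta$ and total length at most $L+3hN$.

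Finally, close each crossing segment by the edge between its ends, which gives a closed walk of length at most $4h$. In total we have at most $2N+1$ closed walks. They cover $P$ and have length at most $L+7hN\le(1+42\gamma^2)L$.
\end{proof}

\section{Subroutine I: Sparse Cycles}\label{sec:cycles}

\subsection{Proof of Lemma~\ref{lem:cert}}

Set $R=2000$, $q=4R^2$ and $\Lambda=2^{q+1}(4R+2)$. Shortcut $Z$ to a cycle, and write it as a sequence whose last entry is a zero-weight copy of its first. For an interval $I$ of a sequence, let $w(I)$ be its length, let $d(I)$ be the distance between its two ends, and let $\nu(I)=w(I)+\beta(I)$. Call $I$ \emph{loose} if
\[\nu(I)>R\cdot\big(d(I)+\hat\beta(I)\big).\]
A loose interval has at least three entries.

While there is a loose interval, we \emph{extract} an inclusion-minimal one. That is, we record it, delete its interior entries from the sequence, and set the weights of its two ends to $0$. This shortens the sequence by $w(I)-d(I)$, and it lowers the value $\nu$ of the sequence by $\nu(I)-d(I)\ge\nu(I)/2$. Summing over the extracted intervals,
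\begin{equation}\label{eq:extract}
\sum_I\big(w(I)-d(I)\big)\le w(Z),\qquad \sum_I\nu(I)\le2\big(w(Z)+\beta(Z)\big).
\end{equation}
The final sequence is not loose and its ends coincide, so its weight is at most $R\hat\beta(Z)$. All other weight lies in the extracted intervals.

\begin{claim}\label{clm:sparse}
For each extracted interval $I$ there is a $\Lambda$-sparse cycle $Q$, possibly empty, on positive-weight entries of $I$, such that $w(Q)\le w(I)+d(I)$ and $\beta(Q)\ge\beta(I)-2\nu(I)/R$.
\end{claim}

\begin{proof}
Let $I'$ be $I$ without its last entry. By minimality, no interval of $I'$ is loose. The \emph{shadow} of a positive-weight entry $v$ of $I'$ is the set of entries $u$ of $I'$ such that the interval $J$ between $u$ and $v$, both included, has $\nu(J)\le2R\beta(v)$. This shadow has weight at most $4R\beta(v)$. Call an entry \emph{deep} if it lies in at least $q$ shadows. By double counting, the deep entries have weight at most $4R\beta(I)/q=\beta(I)/R$.

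Let $Q$ visit, in order, the positive-weight entries of $I'$ that are not deep. The last entry of $I$ has weight at most $\hat\beta(I)<\nu(I)/R$. So both inequalities of the claim hold, and it remains to prove sparsity.

Fix a ball $B(x,\rho)$. Let $u_1$ be the first vertex of $Q$ in the ball. Given $u_i$, let $u_{i+1}$ be the first later vertex of $Q$ in the ball with $\nu([u_i,u_{i+1}])>4R\rho$. Let $u_1,\dots,u_\ell$ be the resulting sequence.

For $i<j$, the interval $J=[u_i,u_j]$ is not loose, and $R\,d(J)\le2R\rho<\nu(J)/2$. Hence $\nu(J)\le2R\hat\beta(J)$, so $J$ lies in the shadow of its heaviest entry. Apply this to $[u_1,u_\ell]$. At least $(\ell-1)/2$ of the $u_i$ lie strictly on one side of its heaviest entry, and we repeat the argument with them. Each round provides a new shadow that contains all the remaining $u_i$. If $\ell\ge2^{q+1}$, we could continue for $q$ rounds, and some $u_i$ would be deep. Therefore $\ell<2^{q+1}$.

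The vertices of $Q$ in the ball lie in $\ell$ intervals, each of length at most $4R\rho$. The edges of $Q$ inside one such interval have total length at most $4R\rho$, and at most two further edges of $Q$ touch it. So the sum in the definition of sparsity is at most $\ell(4R+2)\rho\le\Lambda\rho$.
\end{proof}

By assumption, the cycle $Q$ of Claim~\ref{clm:sparse} satisfies $\frac32\beta(Q)\le w(Q)+4\hat\beta(I)$. Since $I$ is loose, we get
\[\tfrac32\beta(I)\le w(I)+d(I)+4\hat\beta(I)+\frac{3\nu(I)}R\le \big(w(I)-d(I)\big)+\frac{7\nu(I)}R.\]
Summing and using \eqref{eq:extract} gives $\frac32\beta(Z)\le w(Z)+\frac{14}R\big(w(Z)+\beta(Z)\big)+\frac32R\hat\beta(Z)$. For $R=2000$ this reads $1.493\,\beta(Z)\le1.007\,w(Z)+3000\,\hat\beta(Z)$, which proves Lemma~\ref{lem:cert}.

\subsection{Proof of Lemma~\ref{lem:search}}

Let $c$ be a sufficiently large constant that depends only on $\Lambda$. Let $\fset$ be the family of all intersections of at most $c$ sets, each of which is a ball or the complement of a ball. There are at most $n^2$ distinct balls, so $\fset$ has polynomial size.

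\begin{claim}\label{clm:cells}
For every $\Lambda$-sparse cycle $Q$ with at least two vertices, there is a rooted tree of sets from $\fset$, called \emph{cells}, with the following properties. The root is $V$, and the leaves are singletons. Every other cell $U$, as well as the root, has at most $c$ children, which are disjoint subsets of it that cover its vertices on $Q$. At most $c$ edges of $Q$ have exactly one endpoint in any given cell.
\end{claim}

\begin{proof}
Let $Z=V(Q)$ and $\kappa=10^6\Lambda^2$. Let $\rho_0$ be the diameter of $V$, and let $\rho_j=\rho_0\kappa^{-j}$. Let $N_j$ be a maximal subset of $Z$ whose pairwise distances exceed $\rho_j$.

\emph{Packing.} View $Q$ as a circle parametrized by length. For $x\in Z$, define $f_x$ on this circle as follows. At the point at distance $a$ from $u$ on an edge $(u,u')$, its value is $\min\{w(x,u)+a,\ w(x,u')+w(u,u')-a\}$. This function is $1$-Lipschitz and agrees with $w(x,\cdot)$ on $Z$. By sparsity, the set $\{f_x\le\rho\}$ has length at most $2\Lambda\rho$. If $|N_j|\ge2$, then the arcs of length $\rho_j$ centered at the points of $N_j$ are disjoint. Hence, for every $b\ge0$,
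\begin{equation}\label{eq:pack}
|N_j\cap B(x,b\rho_j)|\le(2b+1)\Lambda.
\end{equation}

\emph{Choosing balls.} Say that the ball $B(x,s)$ \emph{passes within $u$} of $z$ if $|w(x,z)-s|\le u$. For $j=0,1,\dots$ in turn, and for each $x\in N_j$ in turn, we choose a \emph{level-$j$ ball} $B(x,s)$ with $s\in[\rho_j,2\rho_j]$ such that:
\begin{enumerate}
\item[(B1)] at most $8\Lambda$ edges of $Q$ have exactly one endpoint in it;
\item[(B2)] for every $i>j$, it passes within $5\rho_i$ of at most $800\Lambda$ points of $N_i$;
\item[(B3)] there is no $z\in Z$ such that both it and an earlier ball pass within $4\rho_{j+1}$ of $z$.
\end{enumerate}
Note first the following consequence for the balls chosen so far:
\begin{equation}\label{eq:few}
\text{at most $14\Lambda$ balls of level at most $j$ pass within $4\rho_j$ of any given $x\in Z$.}
\end{equation}
Indeed, at most one of them has level below $j$, by (B3). Those of level $j$ have their centers in $B(x,6\rho_j)$, so there are at most $13\Lambda$ of them by \eqref{eq:pack}.

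We show that each of the three conditions fails for a set of radii of measure at most $\rho_j/4$, so a good radius exists.

For (B1), an edge $e$ is separated by a set of radii of measure at most $\min\{w(e),\rho_j\}$, and only if it has an endpoint in $B(x,2\rho_j)$. These measures sum to at most $2\Lambda\rho_j$, and we apply Markov's inequality.

For (B2), let $\lambda$ be the image under $f_x$ of the length measure on $\{f_x\le3\rho_j\}$. Its total mass is at most $6\Lambda\rho_j$. By the Hardy--Littlewood maximal inequality, all $s$ outside a set of measure $3\cdot6\Lambda\rho_j/(72\Lambda)=\rho_j/4$ satisfy $\lambda([s-u,s+u])\le72\Lambda\cdot2u$ for every $u>0$. Take $u=5.5\rho_i$ and use the disjoint arcs around the points of $N_i$. This bounds the number of points in (B2) by $792\Lambda$.

For (B3), an earlier ball can cause a violation only if it passes within $2\rho_j+8\rho_{j+1}\le4\rho_j$ of $x$. By \eqref{eq:few} there are at most $14\Lambda$ such balls. A violation at $z$ means that both balls pass within $5\rho_{j+1}$ of the point of $N_{j+1}$ nearest to $z$. By (B2), each earlier ball leaves at most $800\Lambda$ choices for that point, and each choice excludes radii of measure $10\rho_{j+1}$. In total we exclude at most $112000\Lambda^2\rho_{j+1}\le\rho_j/4$.

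\emph{The cells.} The only level-$0$ ball is $V$, and it is the root. The children of a level-$(j-1)$ cell $U$ are obtained by taking each level-$j$ ball, intersecting it with $U$, and removing all earlier level-$j$ balls. We keep the children that meet $Z$. They cover $U\cap Z$, and there are at most $(4\kappa+5)\Lambda$ of them by \eqref{eq:pack}. We stop at a level at which all balls are singletons.

Consider a level-$j$ cell $U$, carved out by the ball with center $x$. It is a nonempty intersection of chosen balls and their complements, and it lies in $B(x,2\rho_j)$. A ball that does not pass within $2\rho_j$ of $x$ either contains $B(x,2\rho_j)$ or misses it, so it can be omitted from this intersection. By \eqref{eq:few}, $U\in\fset$.

By sparsity, at most $2\Lambda$ edges of $Q$ that leave $U$ are longer than $\rho_j$. Every other edge leaving $U$ is separated by a ball of level at most $j$ that passes within $3\rho_j$ of $x$. By \eqref{eq:few} and (B1), there are at most $112\Lambda^2$ such edges.
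\end{proof}

\paragraph{Algorithm.}
The \emph{value} of a family of vertex-disjoint paths is $\frac32$ times their total weight minus their total length. We keep a table entry for each $U\in\fset$ and each list of at most $c+1$ pairs of vertices of $U$. The entry stores vertex-disjoint paths inside $U$ that join these pairs, if we have found any.

We fill the table in order of increasing $|U|$. For a singleton, the only option is the one-vertex path. For a larger $U$, we try all choices of at most $c$ disjoint proper subsets of $U$ from $\fset$, one entry for each of them, and all ways of concatenating their stored paths by edges. We keep the result of largest value that has the required ends. Finally, for each $v'\ne v$, we close the path stored for $V$ and the pair $(v,v')$ into a cycle. We return the best of these cycles and the one-vertex cycle on $v$.

\paragraph{Proof of Correctness.}
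The table has polynomial size, and each entry takes polynomial time. Let $Q$ be a $\Lambda$-sparse cycle through $v$ with at least two vertices, and delete one of its edges at $v$. The resulting path meets each cell of Claim~\ref{clm:cells} in at most $c+1$ subpaths. We induct up the tree of cells, skipping any cell that equals its only child. This shows that the entry for the cell and the ends of these subpaths has at least their value. Applying this to the root proves Lemma~\ref{lem:search}.

\section{Subroutine II: Growing Clusters}\label{sec:grow}

In this section and the next, we fix $L$, a skeleton, and a \emph{price} $p\ge0$. The \emph{profit} of a tour $C$ is $p|C|-w(C)$. A connected multigraph is \emph{fine} if it is given as a union of closed walks, each of diameter at most $8\Delta$.

\begin{lemma}\label{lem:lagr}
There is a randomized polynomial-time algorithm that returns a fine tour containing $W$. If a local tour exists, then the expected profit of the output is at least $pk-1.84L$.
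\end{lemma}

\subsection{The Process}

We maintain a partition of $V$ into \emph{clusters}, initially singletons. Each vertex $v$ has some \emph{money} and a weight $\beta(v)$, and each edge of the complete graph has a \emph{load}. Weights and loads start at $0$. Each vertex starts with money $p$, and each waypoint receives an additional $M=10nh$.

A cluster that does not contain $r$ is \emph{active} if it has money, and \emph{dead} otherwise. All the money of an active cluster is held by one vertex, its \emph{leader}. As the time $t$ advances, each leader loses money at rate $2$ and gains weight at rate $1$. The load of an edge grows at rate $1/2$ for each active cluster that contains exactly one of its endpoints. There are two kinds of steps.

\begin{enumerate}
\item \textbf{Edge step.} When the load of an edge $e$ between two clusters reaches $w(e)$, we add $e$ to a set $F$ and merge the two clusters.
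\item \textbf{Cycle step.} Consider a time $t>0$ at which an edge step occurs or a cluster dies. After all edge steps at this time, we repeat the following for as long as it succeeds. For each vertex $v$ of weight exactly $t$, we apply Lemma~\ref{lem:search}, with the constant $\Lambda$ of Lemma~\ref{lem:cert}, to $v$ and the positive-weight vertices of $B(v,4\Delta)$. If a returned cycle $Q$ has $\adv(Q)\ge0$, we \emph{accept} it. We record $t_Q=t$ and $\beta_Q=\beta(Q)$, pay each vertex $u$ of $Q$ a \emph{refund} of $\beta(u)/2$, and reset its weight to $0$. Then we merge all clusters that meet $Q$.
\end{enumerate}

Every merge creates a new cluster, even if a cycle step involves only one old cluster. If the new cluster is active, we hold a \emph{lottery}: one of its vertices is drawn with probability proportional to its money. The winner receives all the money of the cluster and becomes its leader, and its weight is set to $t$. Thus every leader has weight $t$, and no weight exceeds $t$. In particular, every accepted cycle satisfies
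\begin{equation}\label{eq:accept}
w(Q)+4t_Q\le\tfrac32\beta_Q.
\end{equation}

The process ends when no cluster is active. A \emph{plain run} is the same process without cycle steps.

An accepted cycle has at least three vertices by \eqref{eq:accept}, so each acceptance lowers the number of vertices of positive weight. Hence there are $O(n)$ events, and the process takes polynomial time. We ignore the exponentially small error of simulating the lotteries with random bits.

\begin{observation}\label{obs:time}
The process ends by time $4h$, and no dead cluster contains a waypoint.
\end{observation}

\begin{proof}
Less than $M$ is spent up to time $4h$, so no cluster with a waypoint dies by then. The load of the edge $(x_{i-1},x_i)$ therefore grows at rate at least $1/2$ while its endpoints are in different clusters. So by time $4h$, all waypoints are in the cluster of $r$.

By induction on the steps, at time $t$ every vertex of weight $t$ shares its cluster with a vertex $u$ that has been in active clusters throughout $[0,t)$. This uses the fact that a cycle accepted at time $t$ contains a vertex of weight $t$. If $t>2h$, the cluster must also contain the waypoint nearest to $u$, since otherwise the edge between them would be overloaded. So no cluster is active after time $4h$.
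\end{proof}

It follows that all weights, and the lengths of all edges of $F$, are at most $4h$.

For $X\subseteq V$, let $y(X)$ be the sum, over all clusters that ever exist and meet $X$, of the time for which they are active. For a multigraph or a family of walks, $y$ refers to its vertex set. A tour $P$ crosses every active cluster that it meets at least twice, and loads never exceed lengths. Hence
\begin{equation}\label{eq:dual}
y(P)\le w(P).
\end{equation}
Let $\beta^*$ denote the final weights, and let $\Pi$ be the total final money minus $M|W|$.

\begin{claim}\label{clm:money}
For every fixed set $X\supseteq W$, we have $\E[\Pi]\ge p|X|-\frac32\E[y(X)]-\frac12\E[\beta^*(X)]$. In a plain run, $\Pi\ge p|X|-2y(X)$.
\end{claim}

\begin{proof}
Let $\tau$ be the total time that the vertices of $X$ spend as leaders, so $\tau\le y(X)$. These vertices spend $2\tau$. They gain weight at least $\tau$, and they lose weight only when they are refunded. So their refunds total at least $(\tau-\beta^*(X))/2$. A lottery does not change the conditional expectation of the money of any vertex. Hence the expected final money of $X$ is at least $p|X|+M|W|-\E[\frac32\tau+\frac12\beta^*(X)]$. The other vertices have nonnegative money, which gives the first bound.

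In a plain run there are no refunds, and neither $\Pi$ nor $y$ depends on the lotteries. The same calculation gives the second bound.
\end{proof}

\begin{claim}\label{clm:left}
If $P$ is a local tour, then $\beta^*(P)\le0.68L$ in every outcome.
\end{claim}

\begin{proof}
Let $Q$ be a $\Lambda$-sparse cycle of diameter at most $4\Delta$ whose vertices have positive final weight. Let $v$ be its heaviest vertex and let $t=\beta^*(v)$. A change of weight at a time $t'>t$ results in weight $0$ or $t'$. So the weights on $Q$ are already final when the steps at time $t$ are complete. Since $v$ stopped being a leader at time $t$, cycle steps were attempted at that time. The last attempt failed for $v$, so by Lemma~\ref{lem:search}, $Q$ has negative cover advantage under $\beta^*$.

We may therefore apply Lemma~\ref{lem:cert} to each of the closed walks that cover $P$. This gives
\[\beta^*(P)\le0.675(1+42\gamma^2)L+\frac{13}{\gamma^2}\cdot2010\cdot4h=(0.675+O(\gamma^2))L\le0.68L.\qedhere\]
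\end{proof}

\subsection{Extracting a Tour}

For use in Section~\ref{sec:quota}, we allow an arbitrary family $\hset$ of additional cycles. We regard them as added at time $t_Q=4h$, after all clusters have been created. The accepted cycles and the members of $\hset$ are called \emph{loops}.

For each final cluster that does not contain $r$, we choose a \emph{final edge} of length at most $h$ from it to a waypoint. We contract all loops. We then scan the edges of $F$ in the order in which they were added, followed by the final edges, and keep each edge that does not close a cycle. The result is a spanning tree $K$ of the contracted graph.

A cluster is \emph{disposable} if it is dead at some time and no loop added after its creation meets it. A loop that meets a disposable cluster lies inside it. A set $Y\subseteq V$ is \emph{closed} if $V\setminus Y$ is a union of disposable clusters and $Y$ induces a subtree of $K$. A closed set contains $W$ and all members of $\hset$, and each loop lies either inside it or outside it.

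The set $V$ is closed, and so is the intersection of closed sets. Hence there is a unique minimal closed set $Y(\hset)$. To compute it, start from $\{r\}$, and repeatedly add a vertex that lies in no disposable cluster disjoint from the current set, together with its path to $r$ in $K$. Let $R(\hset)$ be the tour formed by the loops in $Y(\hset)$ and two copies of each edge of $K$ inside $Y(\hset)$.

\begin{claim}\label{clm:cost}
Let $Y=Y(\hset)$. Let $a(\theta)$ be the number of clusters that are active at time $\theta$, meet $Y$, and meet no loop in $Y$ added after time $\theta$. Then
\begin{align}
w(R(\hset))&\le 2\int_0^{4h}a(\theta)\,d\theta+\sum_{\text{loops }Q\subseteq Y}\big(w(Q)+2t_Q\big)+2h|\hset|,\label{eq:cost}\\
\Pi&\le p|Y|-2y(Y)+\tfrac12\sum_{\text{accepted }Q\subseteq Y}\beta_Q.\label{eq:budget}
\end{align}
\end{claim}

\begin{proof}
The set $V\setminus Y$ is a disjoint union of disposable clusters. Each of them has spent, together with the clusters from which it was built, exactly the initial money of its vertices and the refunds of its loops. Removing these amounts from the total balance gives \eqref{eq:budget}.

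For \eqref{eq:cost}, fix a time $\theta<4h$ at which no event occurs, and call a loop \emph{late} if it is added after $\theta$. The loops in $Y$, together with the edges of $K[Y]$ added before $\theta$, split $Y$ into connected \emph{parts}. The other edges of $K[Y]$ form a tree on the parts.

Let $S$ be a cluster at time $\theta$. Any two vertices of $S$ are connected by loops and by edges of $F$ added before $\theta$. By the order of the scan, their path in $K$ uses only such edges. Since $Y$ induces a subtree, $S\cap Y$ lies in a single part.

Call a part \emph{idle} if it contains neither $r$ nor a late loop, and meets no active cluster. An idle part equals $S\cap Y$ for a dead cluster $S$. No late loop in $Y$ meets $S$. A late loop outside $Y$ cannot meet $S$ either, because the disposable cluster outside $Y$ that contains this loop would then contain $S$. So $S$ is disposable. If the part were a leaf of the tree on the parts, then $Y\setminus S$ would be closed, contradicting minimality. Hence idle parts have degree at least $2$.

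Let $N$ be the number of parts that are not idle and do not contain $r$. The degrees of all non-idle parts, including the part of $r$, then sum to at most $2N$. Moreover, $N$ is at most $a(\theta)$ plus the number of late loops in $Y$. Twice the total load on $K[Y]\cap F$ grows at a rate equal to the number of pairs of an active cluster and an edge of $K[Y]\cap F$ leaving it. This rate is at most $2N$. Each edge of $F$ has load equal to its length, so integrating gives
\[2w(K[Y]\cap F)\le2\int_0^{4h}a(\theta)\,d\theta+2\sum_{\text{loops }Q\subseteq Y}t_Q.\]

Finally, suppose that $K[Y]$ contains the final edge of a cluster $S$. Then $S$ meets a member of $\hset$, since otherwise $Y\setminus S$ would be closed. Two such clusters cannot meet the same member, since the later of their final edges would close a cycle. So $K[Y]$ has at most $|\hset|$ final edges, and \eqref{eq:cost} follows.
\end{proof}

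\begin{proof}[Proof of Lemma~\ref{lem:lagr}]
We run the process and return $R(\emptyset)$, which is fine. Let $Y=Y(\emptyset)$, and let the sums below range over the accepted cycles in $Y$.

The weight $\beta_Q$ of an accepted cycle consists of time that its vertices spent as leaders, and of jumps in weight at lotteries. A jump occurs only when some cycle $Q'$ is accepted, it affects one vertex, and it is at most $t_{Q'}$. If that vertex is in $Y$, then so is $Q'$: a disposable cluster containing $Q'$ contains the whole cluster created by $Q'$. Hence the cycles in $Y$ account for leader time at least $\sum_Q(\beta_Q-t_Q)$, and no moment of leadership is counted twice.

A cluster whose leader's time at $\theta$ is counted in this way meets a loop in $Y$ added after $\theta$. So $\int a\le y(Y)-\sum_Q(\beta_Q-t_Q)$. By \eqref{eq:cost}, \eqref{eq:accept} and \eqref{eq:budget},
\[w(R(\emptyset))\le2y(Y)-\sum_Q\big(2\beta_Q-w(Q)-4t_Q\big)\le2y(Y)-\tfrac12\sum_Q\beta_Q\le p|Y|-\Pi.\]
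Thus the profit of the output is at least $\Pi$. For a local tour $P$, Claim~\ref{clm:money}, inequality \eqref{eq:dual} and Claim~\ref{clm:left} give $\E[\Pi]\ge pk-1.5L-0.34L$.
\end{proof}

For a cycle $Q$, let $\bar w(Q)=w(Q)+10h$, and extend $\bar w$ to families by summing. In a plain run we have $\int a=y(Y)-y(\hset)$, so Claim~\ref{clm:cost} also gives the following.

\begin{corollary}\label{cor:score}
In a plain run, the profit of $R(\hset)$ is at least $\score(\hset):=\Pi+2y(\hset)-\bar w(\hset)$.
\end{corollary}

\section{Subroutine III: Meeting the Quota}\label{sec:quota}

The goal of this section is the following lemma.

\begin{lemma}\label{lem:quota}
Suppose that a local tour exists. Let $C_1$ and $C_2$ be fine tours that contain $W$, have profit at least $pk-1.845L$, and satisfy $|C_1|<k\le|C_2|$. Then we can compute in polynomial time a tour with at least $k$ vertices and length at most $(2-2\cdot10^{-4}+O(\gamma))L$.
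\end{lemma}

\subsection{Splitting and Extending}

\begin{claim}\label{clm:split}
Given a fine multigraph $H$, we can compute a family $\cset$ of cycles whose union is connected and has vertex set $V(H)$, such that $\bar w(Q)\le2\Gamma$ for all $Q\in\cset$ and $\bar w(\cset)\le(1+O(\gamma))w(H)+10h$.
\end{claim}

\begin{proof}
Call the closed walks that make up $H$ \emph{blocks}. Take a spanning tree of the incidence graph between blocks and vertices, rooted at a vertex. Repeatedly choose a deepest vertex such that the remaining blocks below it have total length at least $\Delta$, and remove these blocks as a \emph{group}. The blocks left at the end form one more group.

There are at most $w(H)/\Delta+1$ groups, and each is connected and Eulerian. Every vertex of a group is within distance $8\Delta+\Delta$ of the chosen vertex (or of the root, for the last group). So each group has diameter at most $18\Delta$.

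A group of length at most $\Gamma$ is kept as a single closed walk. For a group of length $\ell>\Gamma$, we cut its Euler tour into at most $2\ell/\Gamma$ consecutive walks of length at most $\Gamma+8\Delta$, and close each by an edge. We shortcut all these closed walks to cycles. The closing edges add $O(\Delta/\Gamma)w(H)$, and the terms $10h$ add $O(h/\Delta)w(H)+10h$.
\end{proof}

\begin{claim}\label{clm:extend}
Let $C$ be a tour containing $W$, and let $H$ be a fine multigraph with $s\ge1$ vertices outside $C$. For every $j\le s$, we can add at least $j$ vertices to $C$ at an extra cost of at most $(1+O(\gamma))\frac js\,w(H)+O(\Gamma)$.
\end{claim}

\begin{proof}
Apply Claim~\ref{clm:split}, and assign each of the $s$ vertices to one cycle that contains it. Sort the cycles by increasing $\bar w$ per assigned vertex, and take the shortest prefix with at least $j$ assigned vertices. Without its last cycle, this prefix has $\bar w$-value at most $\frac js\bar w(\cset)$. Attach each chosen cycle to a waypoint by a doubled edge, at cost at most $2h\le10h$.
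\end{proof}

We say that a tour $C^+$ \emph{extends} $C$ if it is obtained from $C$ by attaching doubled trees with edges of length at most $4h$, where each tree meets $C$ in one vertex and the trees are otherwise disjoint.

\begin{claim}\label{clm:nested}
Suppose that $C^+$ extends a tour $C$ containing $W$, that $|C|<k\le|C^+|$, and that both tours have profit at least $pk-D$. Then we can compute a tour with at least $k$ vertices and length at most $(1+O(\gamma))D+O(\Gamma)$.
\end{claim}

\begin{proof}
Let $\alpha=(k-|C|)/(|C^+|-|C|)$. Add the doubled trees to $C$ in order of increasing length per new vertex. For the tree that would bring the count to $k$ or more, use Claim~\ref{clm:extend} to add only the number of vertices still missing. Up to the error in that claim, the length of the result is at most $(1-\alpha)w(C)+\alpha w(C^+)$. Since $(1-\alpha)|C|+\alpha|C^+|=k$, this is at most $D$.
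\end{proof}

From now on, $y$, $\Pi$, $Y(\cdot)$, $R(\cdot)$ and $\score$ refer to a plain run at price $p$. Two families of cycles are \emph{adjacent} if one is obtained from the other by adding a one-vertex cycle, or by inserting one vertex into one cycle.

\begin{claim}\label{clm:adjacent}
If $\hset$ and $\hset'$ are adjacent, then we can compute a tour that extends $R(\hset)$, contains $Y(\hset')$, and has profit at least $\score(\hset)-40h$.
\end{claim}

\begin{proof}
Let $x$ be the vertex in which the two families differ. If $x$ was inserted into a cycle, let $x'$ be another vertex of that cycle. If the two contracted graphs are equal, then so are the trees $K$. Otherwise one contracted graph arises from the other by identifying $x$ with $x'$. Its tree is then obtained from the other tree by deleting a single edge $(u,u')$ on the path between $x$ and $x'$.

Let $\mathcal M$ consist of one-vertex cycles on those of $x,x',u,u'$ that are defined. Adding $\mathcal M$ to a family does not change its tree. The families $\hset\cup\mathcal M$ and $\hset'\cup\mathcal M$ cover the same vertices, so they have the same disposable clusters.

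They also have the same closed sets. This is clear if the trees are equal. Otherwise, deleting $(u,u')$ leaves two components, which separate $u$ from $u'$ and $x$ from $x'$. A set containing these four vertices is connected in either tree if and only if it is connected within each of the two components.

Thus $Y(\hset\cup\mathcal M)=Y(\hset'\cup\mathcal M)$. This set is closed for both $\hset$ and $\hset'$, so it contains $Y(\hset)$ and $Y(\hset')$. Therefore $R(\hset\cup\mathcal M)$ extends $R(\hset)$, and Corollary~\ref{cor:score} bounds its profit.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:quota}}

Let $\alpha=(k-|C_1|)/(|C_2|-|C_1|)$. The profit bounds imply that $w(C_1)\le1.845L$ and that $(1-\alpha)w(C_1)+\alpha w(C_2)\le1.845L$.

\paragraph{Case 1. $w(C_2)>50L$.}
Then $\alpha\le0.037$. The tour $C_2$ has at least $|C_2|-|C_1|$ vertices outside $C_1$. So Claim~\ref{clm:extend} gives a tour with at least $k$ vertices and length at most
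\[w(C_1)+\alpha w(C_2)+O(\Gamma)\le(1+\alpha)\cdot1.845L+O(\Gamma)\le1.92L+O(\Gamma).\]

\paragraph{Case 2. $w(C_2)\le50L$.}
Let $\cset_1$ and $\cset_2$ be the families that Claim~\ref{clm:split} produces from $C_1$ and $C_2$. Then $\bar w(\cset_i)\le w(C_i)+O(\Gamma)\le51L$. Define
\[\sigma(\hset)=\score(\hset)-(pk-2L).\]
Applying Claim~\ref{clm:money} and \eqref{eq:dual} to a local tour gives $\sigma(\emptyset)\ge0$. Applying Claim~\ref{clm:money} to $V(C_i)$ gives $\score(\cset_i)\ge p|C_i|-\bar w(\cset_i)$, so $\sigma(\cset_i)\ge0.15L$ for $i=1,2$.

\begin{claim}\label{clm:chain}
We can compute a sequence of families from $\cset_2$ to $\cset_1$, in which each step adds or removes one of their cycles, and every family has $\sigma\ge2\cdot10^{-4}L$.
\end{claim}

\begin{proof}
Assign each cluster that meets $\cset_2$ to one cycle of $\cset_2$ that it meets. Let $g(Q)$ be twice the total active time of the clusters assigned to $Q$, minus $\bar w(Q)$. Every subfamily $\hset$ of $\cset_2$ satisfies $\sigma(\hset)\ge\sigma(\emptyset)+\sum_{Q\in\hset}g(Q)$, with equality for $\cset_2$ itself.

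Sort $\cset_2$ by decreasing $g(Q)/\bar w(Q)$. A prefix that carries a $\phi$-fraction of $\bar w(\cset_2)$ has
\[\sigma\ge(1-\phi)\sigma(\emptyset)+\phi\,\sigma(\cset_2)\ge0.15\,\phi L.\]
Let $\bset$ be the shortest prefix with $\bar w(\bset)\ge0.07L$, or all of $\cset_2$ if there is none. Then $\bar w(\bset)\le0.08L$, and $\bset$ and all longer prefixes have $\sigma\ge0.15\cdot\frac{0.07}{51}L\ge2\cdot10^{-4}L$. The sequence begins by removing cycles from the end of $\cset_2$ until only $\bset$ remains.

The sequence ends by going from $\bset\cup\cset_1$ to $\cset_1$ in any order. Each family in this stretch has $\sigma\ge\sigma(\cset_1)-\bar w(\bset)\ge0.07L$.

It remains to go from $\bset$ to $\bset\cup\cset_1$. Define $g$ on $\cset_1$ as above, but assign only the clusters that do not meet $\bset$. Add the cycles of $\cset_1$ with $g\ge0$ first, and the others afterwards. The lower bound $\sigma(\bset)+\sum g$ first rises and then falls, and it ends at $\sigma(\bset\cup\cset_1)$. So it never drops below $\min\{\sigma(\bset),\sigma(\bset\cup\cset_1)\}$.
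\end{proof}

We refine this sequence by adding or removing each cycle one vertex at a time, shortcutting the absent vertices. Consecutive families are now adjacent. A partial cycle has $\bar w\le2\Gamma$, so every family has score at least $pk-D_0$, where $D_0=(2-2\cdot10^{-4})L+2\Gamma$.

The first family satisfies $|Y(\cset_2)|\ge k$. Suppose that some family in the sequence has $|Y(\cdot)|<k$. Then there are adjacent families $\hset,\hset'$ in the sequence with $|Y(\hset)|<k\le|Y(\hset')|$. We apply Claim~\ref{clm:nested}, with $D=D_0+40h$, to $R(\hset)$ and the tour from Claim~\ref{clm:adjacent}.

Otherwise $|Y(\cset_1)|\ge k$. The union of the cycles of $\cset_1$ is a tour with $|C_1|<k$ vertices and profit at least $pk-1.85L$, and $R(\cset_1)$ extends it. We apply Claim~\ref{clm:nested} to these two tours, with $D=1.85L$.

In both cases we obtain the bound of Lemma~\ref{lem:quota}.

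\section{The Main Algorithm and its Analysis}\label{sec:main}

\subsection{Proof of Theorem~\ref{thm:tsp}}

We first compute a value $A$ with $\opt\le A\le2\,\opt$ by Garg's algorithm \cite{Gar05}, and we may assume that $A>0$. We add $\gamma^4A/(32n)$ to the distance between every two distinct vertices. All distances are now positive, and $\opt$ has grown by a factor of at most $1+\gamma^4/16$. By trying a constant number of values, we may assume that we know $L$ with $\opt\le L\le(1+\gamma^4/8)\opt$ in the new metric. We use Lemma~\ref{lem:cgrt} with $\xi=\gamma^4/4$.

\paragraph{Algorithm.}
We return the shortest tour with at least $k$ vertices that is produced by any of the following steps.
\begin{enumerate}
\item\label{s1} For all $s,t$, apply Lemma~\ref{lem:cgrt} with $r$ mandatory, and double the tree.
\item\label{s2} Enumerate all sequences $x_0=r,x_1,\dots,x_m=r$ with $m\le2/\gamma^4$ and consecutive distances at most $2h$. For each, delete the vertices at distance more than $h$ from all $x_i$, so that the sequence becomes a skeleton. Then perform Steps~\ref{s3} and~\ref{s4}.
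\item\label{s3} For all $s,t$, apply Lemma~\ref{lem:cgrt} with $W$ mandatory. For each $i$, apply Observation~\ref{obs:link} to the tree and the edge $(x_{i-1},x_i)$.
\item\label{s4} For each price $p=j\gamma L/n$ with $0\le j\le\lceil2n/\gamma\rceil$, run the algorithm of Lemma~\ref{lem:lagr} $\lceil n^2/\gamma\rceil$ times, and let $C(p)$ be the most profitable output. If $|C(0)|\ge k$, output $C(0)$. Otherwise, find consecutive prices $p<p'$ with $|C(p)|<k\le|C(p')|$, if they exist, and apply the algorithm of Lemma~\ref{lem:quota} to these two tours at price $p$.
\end{enumerate}

\paragraph{Proof of Correctness.}
The running time is polynomial because $\gamma$ is a constant. Let $P$ be an optimal cycle. We show that, with high probability, some step produces a tour of length at most $2L-h/2$.

\textbf{Case 1.} Suppose that $P$ has an edge of length at least $h$. Deleting it leaves a path through $r$ with $k$ vertices and length at most $L-h$. For the ends $s,t$ of this path, Step~\ref{s1} gives length at most $2(1+\xi)(L-h)\le2L-h/2$.

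Assume from now on that all edges of $P$ are shorter than $h$. Starting from $r$, let each next waypoint be the first vertex of $P$ that lies at least $h$ further along $P$, and end with $r$. This cuts $P$ into at most $2L/h$ segments of length at most $2h$. Step~\ref{s2} considers this sequence and deletes no vertex of $P$. Taking $s,t$ to be the ends of an edge of $P$, Step~\ref{s3} finds a tree $T$ that contains $W$, has at least $k$ vertices, and has weight at most $(1+\xi)L$.

\textbf{Case 2.} Suppose that $w(P^T_{x_{i-1},x_i})>3h$ for some $i$. Then the edge $(x_{i-1},x_i)$ has cover advantage at least $h$. So Step~\ref{s3} gives length at most $2(1+\xi)L-h=2L-h/2$.

\textbf{Case 3.} Otherwise $P$ is local, by Lemma~\ref{lem:local}. For each price $p$ in Step~\ref{s4}, the profit of one run is at most $pn\le3nL$, and its expectation is at least $pk-1.84L$. By Markov's inequality, it is at least $pk-(1.84+\gamma)L$ with probability $\Omega(\gamma/n)$. So with high probability, every $C(p)$ has at least this profit at its own price.

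If $|C(0)|\ge k$, then $w(C(0))\le(1.84+\gamma)L$ and we are done. At the largest price we have $p\ge2L$, and the profit bound forces $|C(p)|\ge k$. So otherwise the consecutive prices $p<p'$ exist. Since $(p'-p)n=\gamma L$, both $C(p)$ and $C(p')$ have profit at least $pk-(1.84+2\gamma)L\ge pk-1.845L$ at price $p$. Lemma~\ref{lem:quota} gives length at most $(2-2\cdot10^{-4}+O(\gamma))L$. This is at most $2L-h/2$ when $\gamma$ is small enough.

The approximation ratio is therefore at most $(2-\gamma^4/2)(1+\gamma^4/8)(1+\gamma^4/16)\le2-\gamma^4/8$. This proves Theorem~\ref{thm:tsp} with $\eps_0=\gamma^4/8$.

\subsection{Proof of Theorem~\ref{thm:stroll}}

Let $\ell$ be the length of an optimal $k$-stroll, and let $d=w(s,t)$. We return the shorter of two walks.

For the first, we apply Lemma~\ref{lem:cgrt} with $\xi=\eps_0/16$ and double all tree edges outside the $s$-$t$ path. This gives length at most $(2+\eps_0/8)\ell-d$.

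For the second, we apply Theorem~\ref{thm:tsp} with root $s$ and with $t$ mandatory, and append the edge $(s,t)$. Closing the optimal stroll gives a feasible tour of length $\ell+d$. So this walk has length at most $(2-\eps_0)(\ell+d)+d\le(2-\eps_0)\ell+3d$.

The first bound if $d\ge\eps_0\ell/4$, and the second otherwise, gives length at most $(2-\eps_0/8)\ell$. This proves Theorem~\ref{thm:stroll} with $\eps_1=\eps_0/8$.

\section{Future Directions}

We have used the cover advantage of cycles to go below factor $2$ for $k$-TSP and $k$-stroll. The guarantee of Lemma~\ref{lem:lagr} corresponds to a ratio of $1.84$, and nearly all of this improvement is lost in reducing to local tours and in meeting the quota exactly. It would be interesting to avoid these losses, and to find out whether $k$-TSP admits ratio $3/2$. Randomness enters only through the choice of leaders, and we do not know how to remove it. It is also natural to ask whether Lemmas~\ref{lem:cert} and~\ref{lem:search} help for other routing problems in which the set of visited vertices is not prescribed.

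\begin{thebibliography}{AGHJM25}

\bibitem[AB26]{AB26}
A.~Azarmehr and S.~Behnezhad. Metric TSP in sublinear time: Breaking two approximation. arXiv:2611.04283, 2026.

\bibitem[ABHK11]{ABHK11}
A.~Archer, M.~Bateni, M.~Hajiaghayi, and H.~Karloff. Improved approximation algorithms for prize-collecting Steiner tree and TSP. \emph{SIAM J. Comput.}, 40(2), 2011.

\bibitem[AGHJM25]{AGHJM25}
A.~Ahmadi, I.~Gholami, M.~Hajiaghayi, P.~Jabbarzade, and M.~Mahdavi. Breaking a long-standing barrier: $2-\eps$ approximation for Steiner forest. In \emph{FOCS}, 2025.

\bibitem[AK06]{AK06}
S.~Arora and G.~Karakostas. A $2+\eps$ approximation algorithm for the $k$-MST problem. \emph{Math. Program.}, 107(3), 2006.

\bibitem[AR26]{AR26}
M.~Alimi and M.~Ruderer. Improved approximation algorithms for multi-path TSP and ordered TSP. arXiv:2611.29809, 2026.

\bibitem[BGK16]{BGK16}
Y.~Bartal, L.-A.~Gottlieb, and R.~Krauthgamer. The traveling salesman problem: Low-dimensionality implies a polynomial time approximation scheme. \emph{SIAM J. Comput.}, 45(4), 2016.

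\bibitem[BKN24]{BKN24}
J.~Blauth, N.~Klein, and M.~N\"agele. A better-than-1.6-approximation for prize-collecting TSP. In \emph{IPCO}, 2024.

\bibitem[BRV99]{BRV99}
A.~Blum, R.~Ravi, and S.~Vempala. A constant-factor approximation algorithm for the $k$-MST problem. \emph{J. Comput. Syst. Sci.}, 58(1), 1999.

\bibitem[CGRT03]{CGRT03}
K.~Chaudhuri, B.~Godfrey, S.~Rao, and K.~Talwar. Paths, trees, and minimum latency tours. In \emph{FOCS}, 2003.

\bibitem[Chr76]{Chr76}
N.~Christofides. Worst-case analysis of a new heuristic for the travelling salesman problem. Technical report, Carnegie Mellon University, 1976.

\bibitem[CKP12]{CKP12}
C.~Chekuri, N.~Korula, and M.~P\'al. Improved algorithms for orienteering and related problems. \emph{ACM Trans. Algorithms}, 8(3), 2012.

\bibitem[CKT22]{CKT22}
Y.~Chen, S.~Khanna, and Z.~Tan. Sublinear algorithms and lower bounds for estimating MST and TSP cost in general metrics. arXiv:2203.14798, 2022.

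\bibitem[Gar96]{Gar96}
N.~Garg. A 3-approximation for the minimum tree spanning $k$ vertices. In \emph{FOCS}, 1996.

\bibitem[Gar05]{Gar05}
N.~Garg. Saving an epsilon: A 2-approximation for the $k$-MST problem in graphs. In \emph{STOC}, 2005.

\bibitem[GW95]{GW95}
M.~X.~Goemans and D.~P.~Williamson. A general approximation technique for constrained forest problems. \emph{SIAM J. Comput.}, 24(2), 1995.

\bibitem[Li26]{Li26}
H.~Li. Approximating prize-collecting TSP below 1.556. arXiv:2609.24944, 2026.

\bibitem[Tal04]{Tal04}
K.~Talwar. Bypassing the embedding: Algorithms for low dimensional metrics. In \emph{STOC}, 2004.

\bibitem[TZ21]{TZ21}
V.~Traub and R.~Zenklusen. A better-than-2 approximation for weighted tree augmentation. In \emph{FOCS}, 2021.

\bibitem[Zel96]{Zel96}
A.~Zelikovsky. Better approximation bounds for the network and Euclidean Steiner tree problems. Technical report, University of Virginia, 1996.

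\bibitem[ZLX26]{ZLX26}
J.~Zhao, Y.~Liu, and M.~Xiao. A $(1+1/\sqrt2)$-approximation for the multiple-depot traveling salesman problem. arXiv:2609.19537, 2026.

\end{thebibliography}
\end{document}
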